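\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\p}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
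\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Sharp Local Well-posedness for the Incompressible Free-Boundary Magnetohydrodynamics Equations with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the incompressible ideal free-boundary magnetohydrodynamics (MHD) equations with surface tension are locally well-posed in the sense of Hadamard when the velocity and the magnetic field belong to $H^s$ and the free surface to $H^{s+1}$, for every real $s>\frac d2+1$. The dimension $d\ge2$ and the topology of the bounded fluid domain are arbitrary, and no additional regularity of the boundary velocity is assumed. The threshold is optimal: for $1<s\le\frac d2+1$, endpoint included, we construct smooth solutions which exhibit norm inflation. In three dimensions this lowers the $H^{3.5}$ a priori estimate of Luo--Zhang \cite{LZ} and the $H^3$ a priori estimate of Luo--Yang \cite{LY} to $H^{2.5+\delta}$, and it solves the $H^3$ well-posedness problem left open in \cite{LY}.
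\end{abstract}
\tableofcontents

\section{Introduction}
Let $d\ge2$ and let $\MM$ be $\R^d$ or $\T^{d-1}\times\R$. We study a perfectly conducting inviscid fluid which fills a bounded connected region $\Omega(t)\subset\MM$. Its velocity $u$, magnetic field $B$ and total pressure $P$ satisfy
\begin{equation}\label{MHD}
\begin{cases}
\p_tu+u\cdot\nab u-B\cdot\nab B+\nab P=0&\text{in }\Omega(t);\\
\p_tB+u\cdot\nab B-B\cdot\nab u=0&\text{in }\Omega(t);\\
\dive u=\dive B=0&\text{in }\Omega(t).
\end{cases}
\end{equation}
The boundary of $\Omega(t)$ is the disjoint union of two closed hypersurfaces: a free surface $\Gamma(t)\neq\emptyset$ and a fixed smooth wall $\Sigma$, which may be empty. Let $n$ be the outer unit normal, $\II$ the second fundamental form (the tangential derivative of $n$) and $\kappa=\tr\II$. For a fixed surface tension coefficient $\sigma>0$, we impose
\begin{equation}\label{BC}
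\begin{cases}
\Gamma(t)\text{ has normal velocity }u\cdot n;\\
P=\sigma\kappa,\quad B\cdot n=0&\text{on }\Gamma(t);\\
u\cdot n=B\cdot n=0&\text{on }\Sigma.
\end{cases}
\end{equation}
In the Els\"asser variables $W^\pm=u\pm B$, with $D^\pm=\p_t+W^\pm\cdot\nab$, system \eqref{MHD} becomes
\begin{equation}\label{els}
D^\mp W^\pm+\nab P=0,\qquad\dive W^\pm=0,
\end{equation}
and both $D^+$ and $D^-$ are tangent to the space-time boundary. At each time the pressure is determined by
\begin{equation}\label{pres}
-\Delta P=\tr(\nab W^+\nab W^-)\ \text{ in }\Omega,\qquad P=\sigma\kappa\ \text{ on }\Gamma,\qquad\nab_nP=\II(W^+,W^-)\ \text{ on }\Sigma.
\end{equation}
The area of the free surface satisfies $\frac d{dt}|\Gamma(t)|=\int_{\Gamma(t)}\kappa\,u\cdot n$. Hence, if $Y$ is a smooth, time-independent, divergence-free field with compact support in the fluid, then
\begin{equation}\label{energy}
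\frac d{dt}\Big(\frac12\int_{\Omega(t)}|W^\pm-Y|^2+\sigma|\Gamma(t)|\Big)=-\int_{\Omega(t)}(W^\pm-Y)\cdot(W^\mp\cdot\nab Y).
\end{equation}
For $Y=0$ this is the conservation of energy and cross helicity. It suggests that the surface should have one more derivative than $u$ and $B$.

\subsection{History and background}

\noindent\textbf{Earlier work}

When $B=0$, \eqref{MHD}--\eqref{BC} is the free-boundary Euler system with surface tension. Shatah--Zeng \cite{SZ1,SZ2} developed a geometric theory of capillary free boundaries and interfaces with velocity in $H^{3k/2}$, $k$ an integer. Disconzi--Kukavica--Tuffaha \cite{DKT} obtained Lagrangian a priori estimates in three dimensions with velocity in $H^{2.5+\delta}$. For irrotational flows below a graph, Alazard--Burq--Zuily \cite{ABZ} proved well-posedness at the regularity corresponding to $s>\frac d2+1$, and dispersion allows one to go lower in that case (see for instance \cite{Ng}). With vorticity, Bourgain--Li \cite{BL} showed that the Euler equations in $\R^2$ and $\R^3$ are ill-posed in $H^{\frac d2+1}$. For the MHD equations in $\R^3$, strong ill-posedness in supercritical Sobolev spaces is due to Wan--Ye--Yin \cite{WYY}.

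For free-boundary MHD with $\sigma=0$, under the Taylor sign condition, Ifrim--Pineau--Tataru--Taylor \cite{IPTT} proved Hadamard well-posedness for $s>\frac d2+1$, assuming additional regularity along $B$. Hao--Yang \cite{HY2} removed that assumption for $d=3$, $\frac52<s<4$ and domains diffeomorphic to a ball.

For $\sigma>0$ and $d=3$, the first a priori estimate is that of C.~Luo and J.~Zhang \cite{LZ}. It concerns the initial domain $\T^2\times(0,1)$ and requires $u_0,B_0\in H^{3.5}$ together with $u_0|_\Gamma\in H^4$. Gu--Luo--Zhang \cite{GLZ} then proved local well-posedness at the $H^{4.5}$ level. Liu--Xin \cite{LX} adapted the method of \cite{SZ2} to simply connected plasma regions, and they allow a vacuum magnetic field. They obtained existence in $H^{3k/2}$ for integers $k\ge2$, and uniqueness and continuous dependence for $k\ge3$; see \cite{LL} for two dimensions. In general bounded domains, a priori estimates were proved in $H^6$ by Hao--Yang \cite{HY1} and in $H^3$ by T.~Luo and S.~Yang \cite{LY}, who list $H^3$ well-posedness in such domains as an open problem.
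\bigskip

\noindent\textbf{Results of this paper}

We determine the Sobolev threshold for \eqref{MHD}--\eqref{BC}. A priori estimates, existence, uniqueness and continuous dependence hold for all $s>\frac d2+1$, and the a priori estimate is false at $s=\frac d2+1$. The proof does not rely on any earlier existence theorem for free boundary problems. We keep $\sigma$ fixed, and we do not treat the limit $\sigma\to0$ or a vacuum magnetic field.

\subsection{MHD system on a reference domain and the main results}
Fix a smooth bounded connected domain $\Omega_*\subset\MM$ with boundary $\Gamma_*\sqcup\Sigma$, and a smooth vector field $\nu$ along $\Gamma_*$ pointing strictly outward. Let $\ell>0$ be such that $(y,z)\mapsto y+z\nu(y)$ embeds $\Gamma_*\times[-\ell,\ell]$ as a collar disjoint from $\Sigma$. A function $h$ on $\Gamma_*$ with $\|h\|_{L^\infty}<\ell$ defines a surface $\Gamma_h=\{z=h(y)\}$ and a domain $\Omega_h$ with boundary $\Gamma_h\sqcup\Sigma$. Every $C^1$ free surface has this form for a suitable choice of $\Omega_*$ and $\nu$.

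We use a regularizing diffeomorphism of the kind described in \cite{La}. Let $\Lambda_*=(1-\Delta_{\Gamma_*})^{1/2}$ and
\begin{equation}\label{X}
Eh(y,z)=\chi(z)\,e^{\tau z\Lambda_*}h(y)\quad(-\ell\le z\le0),\qquad X_h=\mathrm{Id}+(Eh)\,\nu\ \text{ on }\Omega_*.
\end{equation}
Here $\chi$ is smooth, $\chi(0)=1$, $\chi=0$ near $-\ell$, and $Eh=0$ outside the collar. Suppose that $h$ ranges over a bounded subset of $H^{r+1}(\Gamma_*)$, $r>\frac d2+1$, on which $\|h\|_{L^\infty}\le\ell_1<\ell$. Choose $\chi$ with $\ell_1\|\chi'\|_{L^\infty}<1$, and then $\tau>0$ small. Since $e^{\tau z\Lambda_*}$ is a contraction on $L^\infty$, we have $1+\p_zEh\ge c>0$. Thus $X_h:\Omega_*\to\Omega_h$ is a diffeomorphism, with uniform bounds.

\begin{defn}
The state space $\HH^s$ consists of the triples $\uu=(h,u,B)$ such that $h\in H^{s+1}(\Gamma_*)$, $\|h\|_{L^\infty}<\ell$, the fields $u,B\in H^s(\Omega_h)$ are divergence-free, $u\cdot n=0$ on $\Sigma$, and $B\cdot n=0$ on $\p\Omega_h$. We write
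\[
\|\uu\|_{\HH^s}=\|h\|_{H^{s+1}(\Gamma_*)}+\|u\|_{H^s(\Omega_h)}+\|B\|_{H^s(\Omega_h)},
\]
where $H^s(\Omega_h)$ carries the norm of restrictions from $\MM$. For $s>\frac d2+1$, convergence in $\HH^s$ means convergence of $(h,u\circ X_h,B\circ X_h)$ in $H^{s+1}\times H^s\times H^s$. A \emph{solution} in $L^\infty\HH^s$ is a bounded curve in $\HH^s$ with $\sup_t\|h\|_{L^\infty}<\ell$, such that this triple is Lipschitz in time with values in $L^2$ and \eqref{MHD}--\eqref{BC} hold with $P$ given by \eqref{pres}.
\end{defn}

All constants may depend on $\sigma$ and on the reference geometry.

\begin{thm}\label{main}
Let $d\ge2$, $s_0>\frac d2+1$, $M>0$ and $0<\ell_0<\ell$. There is $T=T(s_0,M,\ell_0)>0$ such that the following holds for every $s\ge s_0$ and every $\uu_0=(h_0,u_0,B_0)\in\HH^s$ with $\|\uu_0\|_{\HH^{s_0}}<M$ and $\|h_0\|_{L^\infty}<\ell_0$.

(1) There is a solution $\uu\in C([0,T];\HH^s)$ of \eqref{MHD}--\eqref{BC} with data $\uu_0$, and
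\begin{equation}\label{apriori}
\sup_{0\le t\le T}\big(\|\uu(t)\|_{\HH^s}+\|P(t)\|_{H^{s-1/2}(\Omega(t))}\big)\le C(s,s_0,M,\ell_0,\|\uu_0\|_{\HH^s}).
\end{equation}

(2) This solution is unique in $L^\infty\HH^r$, for any $r>\frac d2+1$.

(3) The map $\uu_0\mapsto\uu$ is continuous from this set of data in $\HH^s$ to $C([0,T];\HH^s)$.
\end{thm}

Since $T$ does not depend on $s$, a solution can be continued in $\HH^s$ as long as $\|h\|_{L^\infty}$ stays away from $\ell$ and one norm $\HH^{s_0}$, $s_0>\frac d2+1$, stays bounded. The next theorem shows that the range of $s$ cannot be enlarged.

\begin{thm}\label{sharp}
Let $d\ge2$ and $1<s\le\frac d2+1$. Let $\Omega_*$ be a ball with $\Sigma=\emptyset$, or the slab $\T^{d-1}\times(0,1)$ with $\Sigma$ its bottom. For every $\epsilon>0$ there is a smooth solution of \eqref{MHD}--\eqref{BC} on an interval $[0,t_*]$, $t_*\le\epsilon$, with $h_0=0$, $u_0,B_0\in C_c^\infty(\Omega_*)$ and
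\[
\|u_0\|_{H^s}+\|B_0\|_{H^s}\le\epsilon,\qquad\|u(t_*)\|_{H^s}+\|B(t_*)\|_{H^s}\ge\epsilon^{-1}.
\]
For the slab with $d\ge3$, the same holds when $0<s\le1$.
\end{thm}

\begin{rmk}
The setting of \cite{LZ} is the slab with $d=3$ and $h_0=0$. For $s>\frac d2+1$, the flow $\eta$ of a field in $L^1_tH^s$ is an $H^s$ diffeomorphism \cite{BV}. Theorem \ref{main} therefore bounds $\eta$, $u\circ\eta$ and $B\circ\eta$ in $H^s$ in terms of $\|u_0\|_{H^s}+\|B_0\|_{H^s}$ alone, for every $s>\frac52$. By Theorem \ref{sharp}, there is no a priori $H^s$ bound for $(u,B)$ when $0<s\le\frac52$. The functional in \cite{LZ} also contains time derivatives, such as $\|\p_t^2\eta\|_{H^{2.5}}$. Those bounds reflect the hypothesis $u_0|_\Gamma\in H^4$ and are not claimed here: in $\HH^s$ a time derivative of $u$ costs $\frac32$ space derivatives.
\end{rmk}

\subsection{Strategy and organisation of the paper}
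By rescaling $t$, $u$, $B$ and $P$, we assume from now on that $\sigma=1$.
\bigskip

\noindent\textbf{A first order system for the curvature}

Three ingredients come from Shatah--Zeng \cite{SZ1,SZ2}; see also \cite{LX} for MHD. They are the evolution equation of the mean curvature, the third order operator $\cA\approx-\Delta_\Gamma\cN$, where $\cN$ is a Dirichlet--Neumann map, and a modified curvature $k$ which determines the surface. We combine them with the Els\"asser derivatives, which are also used in \cite{IPTT}, to obtain
\begin{equation}\label{model}
D^+k=\xi,\qquad D^-\xi+\cA k=R,\qquad k\in H^{s-1},\quad\xi\in H^{s-5/2}.
\end{equation}
The two equations are transported by different fields, and this absorbs the whole magnetic tension. Section \ref{sec:dc} shows that $R\in H^{s-5/2}$ when $s>\frac d2+1$.
\bigskip

\noindent\textbf{Boundary energies of fractional order}

Energies built from integer powers of $\cA$ only reach $s\in\frac32\mathbb N$. We use real powers. The coupling terms in \eqref{model} still cancel exactly, so no symbolic expansion of $\cN$ is needed. What must be shown is that these norms are almost conserved under transport by any $H^s$ field which moves the surface. This is the key estimate, and it is proved in Section \ref{sec:bdry}.
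\bigskip

\noindent\textbf{Arbitrary topology}

The vorticities do not determine $W^\pm$ in a general domain. As in gauge formulations of the Euler equations, we evolve unconstrained fields $w^\pm$ which differ from $W^\pm$ by gradients. The unknowns $(h,\xi,w^+,w^-)$ then range over an open subset of a Hilbert space, and a regularization by the resolvent of $\cA$ turns the system into an ordinary differential equation. Section \ref{sec:close} constructs smooth solutions in this way. It then passes to rough data by means of the $L^2$ difference estimate of Section \ref{sec:diff}.
\bigskip

\noindent\textbf{Norm inflation}

In a ball or a slab, any compactly supported divergence-free $W^+$ gives a steady state when $W^-=0$. In Section \ref{sec:infl} we choose one which is small in $H^{\frac d2+1}$ and has a strong hyperbolic point, and we let it compress a wave packet placed in $W^-$. The idea of superposing many scales and then adding a high frequency perturbation is taken from \cite{BL}.

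\paragraph*{List of symbols:}
\begin{itemize}
\item $\Omega=\Omega_h$, $\Gamma=\Gamma_h$, $X=X_h$. Functions, and Cartesian components of vector fields, are identified with their pull-backs by $X$.
\item $\nab,\dive,\Delta,\nab_\Gamma,\Delta_\Gamma$: the operators of $\Omega$ and $\Gamma$. The symbol $\p$ denotes derivatives on $\Omega_*$ or $\Gamma_*$, so $\nab=(\p X)^{-T}\p$. In Sections \ref{sec:pre}--\ref{sec:close}, $\p_t$ is taken at a fixed point of $\Omega_*$.
\item $D_V=\p_t+v\cdot\p$, with $v=(\p X)^{-1}(V-\p_tX)$: the material derivative along $V$. We say that $V$ \emph{moves} $\Omega$ if $v$ is tangent to $\p\Omega_*$.
\item $\|\cdot\|_b$: the norm of $H^b(\Omega_*)$. $|f|_b=\|\Lambda_*^bf\|_{L^2}$: the norm of $H^b(\Gamma_*)$, and similarly on $\Sigma$.
\end{itemize}

\section{Preliminary Lemmas}\label{sec:pre}
Fix $s_0,M,\ell_0$ as in Theorem \ref{main}. Choose $\ell_1\in(\ell_0,\ell)$ and $r_0$ with $\max\{\frac d2+1,s_0-\frac14\}<r_0<s_0$. All surfaces will belong to
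\[
\cB=\{h:\ |h|_{r_0+1}<M+1,\ \|h\|_{L^\infty}<\ell_1\},
\]
and we fix the map \eqref{X} accordingly. Until the end of Section \ref{sec:rec}, $(r,s)$ denotes any pair with
\begin{equation}\label{rs}
r_0\le r\le s\le r+\tfrac14 .
\end{equation}
Note that $r>2$. \emph{The constants in $\lesssim$ and $\simeq$ may depend on the indices, on the parameters just fixed, and on an upper bound for $|h|_{r+1}$, but on no higher norm of $h$.}

The operator $E$ maps $H^b(\Gamma_*)$ to $H^{b+1/2}(\Omega_*)$ for $b\ge-\frac12$. Hence $(\p X)^{\pm1}$ is bounded in $H^{r+1/2}(\Omega_*)$, the normal and the metric of $\Gamma$ in $H^r(\Gamma_*)$, and $\II$ in $H^{r-1}(\Gamma_*)$. Moreover $\|f\|_{H^b(\Omega)}\simeq\|f\|_b$ for $0\le b\le s+1$.

The first lemma lists standard consequences of the paraproduct decomposition \cite[Chapter 2]{BCD}.

\begin{lem}\label{prod}
Consider a smooth compact manifold of dimension $m$. If it has a boundary, all indices below are nonnegative.

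(1) If $p>\frac m2$, multiplication by an element of $H^p$ is bounded on $H^b$ for $|b|\le p$. If $0<b<p$, there is $\gamma>0$ such that $\|fg\|_{H^b}\le C\|f\|_{L^\infty}\|g\|_{H^b}+C\|f\|_{H^p}\|g\|_{H^{b-\gamma}}$.

(2) If $p+q>0$, $b\le\min\{p,q\}$, $b<p+q-\frac m2$ and $\gamma\ge0$, then
\[
\|fg\|_{H^{b+\gamma}}\le C\big(\|f\|_{H^{p+\gamma}}\|g\|_{H^q}+\|f\|_{H^p}\|g\|_{H^{q+\gamma}}\big).
\]
\end{lem}

We only need elliptic estimates strictly below the regularity of the coefficients.

\begin{lem}\label{ell}
Let $h\in\cB\cap H^{r+1}$.

(1) Let $0\le b\le r+\frac14$ and $\lambda\in\{0,1\}$. The variational solution of
\[
\dive(\nab\phi+F)-\lambda\phi=f\ \text{ in }\Omega,\qquad\phi=g\ \text{ on }\Gamma,\qquad(\nab\phi+F)\cdot n=g'\ \text{ on }\Sigma
\]
satisfies $\|\phi\|_{b+1}\lesssim\|F\|_b+\|f\|_{\max\{b-1,0\}}+|g|_{b+1/2}+|g'|_{b-1/2}$. The same holds for the condition $(\nab\phi+F)\cdot n=g$ on $\Gamma$, with $|g|_{b-1/2}$ on the right. In that case, if $\lambda=0$, the data must be compatible and $\phi$ is taken with mean zero.

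(2) For $-2\le b\le r-2$, the operator $1-\Delta_\Gamma:H^{b+2}\to H^b$ and its inverse have norms $\lesssim1$.

(3) If $A^{ij}$ is a uniformly positive symmetric tensor on $\Gamma_*$ with $|A|_r\lesssim1$, then $A^{ij}\p_i\p_j:H^{s+1}\to H^{s-1}$ is Fredholm of index zero, and $|f|_{s+1}\lesssim|A^{ij}\p_i\p_jf|_{s-1}+|f|_0$.
\end{lem}
\begin{proof}
On $\Omega_*$, the equation in (1) is in divergence form with coefficients in $H^{r+1/2}\subset C^1$. The case $b=0$ is the Lax--Milgram lemma, the case $b=1$ is classical $H^2$ regularity, and the cases in between follow by interpolation. For $b>1$, freeze the coefficients on small patches and use the estimates for smooth coefficients. By Lemma \ref{prod}(1), the error is at most a small multiple of $\|\phi\|_{b+1}$ plus $C\|\phi\|_{b+1-\gamma}$, and it is absorbed by interpolation with the case $b=0$. The method of continuity gives solvability in $H^{b+1}$. The same argument on $\Gamma_*$ proves (3), and (2) for $b\ge0$. The rest of (2) follows by duality and interpolation, since the area density lies in $H^r$ and so is a multiplier of $H^{\pm2}$.
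\end{proof}

The mean curvature has the form
\begin{equation}\label{kform}
\kappa=-A^{ij}(y,h,\p h)\,\p_i\p_jh+A^0(y,h,\p h),
\end{equation}
with smooth functions $A^0$ and $(A^{ij})>0$. By Lemma \ref{ell}(3),
\begin{equation}\label{hk}
1+|h|_{s+1}\simeq1+|\kappa|_{s-1}.
\end{equation}

Let $\PP$ be the $L^2(\Omega)$-orthogonal projection onto divergence-free fields tangent to $\p\Omega$. Its kernel consists of the gradients, and it is bounded on $H^s$ by Lemma \ref{ell}(1). Let $\PP_*$ be the same projection for the smooth domain $\Omega_*$. The Hodge inequality on $\Omega_*$, which holds for any topology \cite[Chapter 5]{Ta}, gives
\begin{equation}\label{hodge}
\|\PP_*Z\|_s\le C\Big(\|Z\|_0+\sum_{i,j}\|\p_iZ_j-\p_jZ_i\|_{s-1}\Big).
\end{equation}

The next lemma is the $J$-method of real interpolation \cite[Chapter 3]{BeL}. It holds on $\Omega_*$, $\Gamma_*$ and $\MM$.

\begin{lem}\label{sum}
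Let $0\le p<b<q$. If $\|f_j\|_{H^p}\le2^{j(p-b)}c_j$ and $\|f_j\|_{H^q}\le2^{j(q-b)}c_j$, then $\|\sum_jf_j\|_{H^b}\le C\|(c_j)\|_{\ell^2}$.
\end{lem}

Finally, we introduce the boundary norms. For $f$ on $\Gamma$, let $\cH f$ solve $\Delta\cH f=\cH f$ in $\Omega$, with $\cH f=f$ on $\Gamma$ and $\nab_n\cH f=0$ on $\Sigma$. Set
\[
\cN f=\nab_n\cH f|_\Gamma,\qquad\cA=(1-\Delta_\Gamma)\cN.
\]
Let $\cX$ be the space $H^{1/2}(\Gamma_*)$ with the inner product
\[
(f,g)=\int_\Gamma g\,\cN f=\int_\Omega\nab\cH f\cdot\nab\cH g+\cH f\,\cH g.
\]
The operator $\cN:H^b\to H^{b-1}$ and its inverse have norms $\lesssim1$ for $\frac12\le b\le r+\frac12$. This follows from Lemma \ref{ell}(1) at the two endpoints, and by interpolation in between. Consequently
\[
(\cA f,f)=\int_\Gamma|\nab_\Gamma\cN f|^2+|\cN f|^2\simeq|f|_2^2 .
\]
Thus $\cA$ is a positive self-adjoint operator on $\cX$ with form domain $H^2$ and compact inverse. We define
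\[
\Lambda=\cA^{1/3},\qquad(f,g)_{b,h}=(\Lambda^{b-1/2}f,\Lambda^{b-1/2}g),\qquad|f|_{b,h}^2=(f,f)_{b,h}.
\]
By construction,
\begin{equation}\label{cancel}
(\cA f,g)_{s-5/2,h}=(f,g)_{s-1,h}.
\end{equation}

\begin{lem}\label{equiv}
For $-2\le b\le r+\frac12$ we have $|f|_{b,h}\simeq|f|_b$.
\end{lem}
\begin{proof}
The case $b=2$ was just proved. Next,
\[
|f|_{-1,h}=\sup_g\frac{(f,g)}{|g|_{2,h}}=\sup_g\frac{\int_\Gamma f\,\cN g}{\|\cN g\|_{H^1(\Gamma)}}\simeq|f|_{-1},
\]
and interpolation gives $-1\le b\le2$. For $1\le b\le r+\frac12$, the map $\cA:H^b\to H^{b-3}$ is an isomorphism by Lemma \ref{ell}(2), and $|\cA f|_{b-3,h}=|f|_{b,h}$. Hence the statements for $b$ and for $b-3$ are equivalent. This covers the remaining indices.
\end{proof}

\section{Div-Curl and Pressure Estimates}\label{sec:dc}
Fix a smooth $h_0$ with $|h_0|_{s_0+1}\le M$ and $\|h_0\|_{L^\infty}\le\ell_0$. Let $a$ be a large constant, to be chosen in Lemma \ref{inv} independently of $h_0$, and let
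\[
\cO=\{h:\ |h-h_0|_{r_0+1}<a^{-1}\}\subset\cB.
\]
Our unknown is
\[
U=(h,\xi,w^+,w^-)\in Y^s:=H^{s+1}(\Gamma_*)\times H^{s-5/2}(\Gamma_*)\times H^s(\MM;\R^d)^2,\qquad h\in\cO.
\]
We write $\cC_r$ for a generic nondecreasing function of $\|U\|_{Y^r}$. In this section we express all other quantities in terms of $U$, and we prove the following bounds.

\begin{prop}\label{tame}
The quantities $W^\pm,v^\pm,F^\pm,R$ defined in \eqref{W}, \eqref{vF} and \eqref{R} satisfy
\begin{equation}\label{tamebd}
\|W^\pm\|_s+\|v^\pm\|_s+\|F^\pm\|_s+|R|_{s-5/2}\le\cC_r\,(1+\|U\|_{Y^s}).
\end{equation}
In these norms they are locally Lipschitz functions of $U\in Y^s$.
\end{prop}

\subsection{The modified curvature}
In the collar, set $\rho=a\,(z-\tilde h(y))$, where $\tilde h=e^{-\Lambda_*/a}h_0$. Every derivative of $\rho$ is bounded in terms of $a$ and $M$. Define
\[
k=\kappa+\rho|_\Gamma=\kappa+a(h-\tilde h).
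\]
If a surface is locally parametrized by $\eta$, with metric $g_{ij}$, then
\begin{equation}\label{kpar}
k=-g^{ij}\,n\cdot\p_i\p_j\eta+\rho(\eta),
\end{equation}
where $g^{ij}n$ is a smooth function of $\p\eta$. Let $\cK Z$ and $\cQ(Z,Z')$ be the first and second derivatives of \eqref{kpar} with respect to $\eta$, in the directions of vector fields $Z,Z'$ along the surface. They do not depend on the parametrization. By using one which is transported by $V$, we see that for smooth surfaces moved by $V$,
\begin{equation}\label{Dk}
D_Vk=\cK V,\qquad D_V(\cK Z)=\cK(D_VZ)+\cQ(V,Z).
\end{equation}
The classical formula for the variation of the mean curvature reads
\begin{equation}\label{K}
\cK Z=-\Delta_\Gamma(Z\cdot n)+(\nab_n\rho-|\II|^2)\,Z\cdot n+Z\cdot\nab_\Gamma k.
\end{equation}

To estimate $\cK$ and $\cQ$, take $\eta=X|_{\Gamma_*}$ in \eqref{kpar}. Up to coefficients bounded in $H^r$, the terms of $\cK Z$ are $\p^2Z$, $\p^2\eta\,\p Z$ and $Z$. Those of $\cQ(Z,Z')$ are $\p Z\,\p^2Z'$, $\p Z'\,\p^2Z$, $\p^2\eta\,\p Z\,\p Z'$ and $ZZ'$. Since $r-\frac32>\frac{d-1}2$ and $|s-\frac52|\le r-\frac32$, Lemma \ref{prod}(1) gives
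\begin{equation}\label{KQ}
\begin{aligned}
|\cK Z|_{s-5/2}&\lesssim|Z|_{s-1/2},\\
|\cQ(Z,Z')|_{s-5/2}&\lesssim|Z|_{r-1/2}|Z'|_{s-1/2}+|Z|_{s-1/2}|Z'|_{r-1/2}.
\end{aligned}
\end{equation}

For a function $\zeta$ on $\Gamma$, let $\cG\zeta=\nab\psi$, where
\[
\Delta\psi=\frac1{|\Omega|}\int_\Gamma\zeta\ \text{ in }\Omega,\qquad\nab_n\psi=\zeta\ \text{ on }\Gamma,\qquad\nab_n\psi=0\ \text{ on }\Sigma.
\]
By Lemma \ref{ell}(1), $\|\cG\zeta\|_{b+1/2}\lesssim|\zeta|_b$ for $\frac12\le b\le r-\frac14$. We define
\[
\cT\zeta=\cK(\cG\zeta),\qquad\cL\alpha=\cK(\alpha\nu).
\]
Note that $\cL$ is the derivative of the map $h\mapsto k$.

\begin{lem}\label{inv}
If $a$ is large enough, then for all $h\in\cO\cap H^{r+1}$ the operators $\cT,\cL:H^{s-1/2}\to H^{s-5/2}$ are invertible, and their inverses have norms $\lesssim1$. If also $h\in H^{s+1}$, then
\begin{equation}\label{Ltop}
|\cL^{-1}f|_{s+1}\lesssim|f|_{s-1}+|h|_{s+1}|f|_{r-1}.
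\end{equation}
\end{lem}
\begin{proof}
Let $Z_\zeta$ denote either $\cG\zeta|_\Gamma$ or $\zeta\nu/(\nu\cdot n)$. In both cases $Z_\zeta\cdot n=\zeta$ and $|Z_\zeta|_b\lesssim|\zeta|_b$ for $\frac12\le b\le r-\frac14$. For the first claim it suffices to invert $\zeta\mapsto\cK Z_\zeta$.

We begin with coercivity. In this paragraph $c$ and $C$ depend only on $\cB$, and not on $a$. Since $|h-\tilde h|_{r_0}\le(M+1)/a$, we have $|\nab_\Gamma\rho|\le C$ pointwise. Since $\nu\cdot\nab\rho=a$, it follows that $\nab_n\rho\ge ca-C$. Also $|\II|\le C$ pointwise, and $|Z_\zeta\cdot\nab_\Gamma\kappa|_{-1/2}\le C|\zeta|_{1/2}$ because $H^{1/2}\cdot H^{r_0-2}\subset H^{-1/2}$. By \eqref{K},
\[
\int_\Gamma\zeta\,\cK Z_\zeta\ge c|\zeta|_1^2+ca|\zeta|_0^2-C|\zeta|_{1/2}^2\ge\frac c2|\zeta|_1^2
\]
for $a$ large. We fix such an $a$, also large enough that $\cO\subset\cB$. Then $|\zeta|_1\lesssim|\cK Z_\zeta|_{-1}$.

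Lemma \ref{prod}(2) gives $H^{s-3/4}\cdot H^{r-2}\subset H^{s-5/2}$, so by \eqref{K},
\[
|\cK Z_\zeta-(1-\Delta_\Gamma)\zeta|_{s-5/2}\lesssim|\zeta|_{s-3/4}.
\]
Thus $\zeta\mapsto\cK Z_\zeta$ is injective and is a compact perturbation of an isomorphism. It is therefore invertible. The bound for the inverse follows by interpolating $|\zeta|_{s-3/4}$ between $|\zeta|_1$ and $|\zeta|_{s-1/2}$.

By \eqref{kform}, $\cL$ is the sum of $-A^{ij}\p_i\p_j$ and a first order operator whose coefficients have $H^{s-1}$ norms $\lesssim1+|h|_{s+1}$. By Lemma \ref{ell}(3), $\cL:H^{s+1}\to H^{s-1}$ has index zero, hence is invertible, and
\[
|\alpha|_{s+1}\lesssim|\cL\alpha|_{s-1}+(1+|h|_{s+1})|\alpha|_s .
\]
For $s=r$, interpolation with the first claim gives $|\alpha|_{r+1}\lesssim|\cL\alpha|_{r-1}$. Using this to bound $|\alpha|_s$ proves \eqref{Ltop}.
\end{proof}

\subsection{Control of $W^\pm$, $v^\pm$ and $F^\pm$}
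Given $U$, we restrict $w^\pm$ to $\Omega_*$, regard them as fields on $\Omega$, and define
\begin{equation}\label{W}
\zeta=\cT^{-1}(\xi-\cK\PP w^+),\qquad W^\pm=\PP w^\pm+\cG\zeta .
\end{equation}
Then $W^\pm-w^\pm$ are gradients, $\dive W^+=\dive W^-$ is constant in space, and
\begin{equation}\label{Wprop}
\cK W^+=\xi,\qquad W^\pm\cdot n=\zeta\ \text{ on }\Gamma,\qquad W^\pm\cdot n=0\ \text{ on }\Sigma.
\end{equation}
Since $\cT$ is injective, these properties characterize $W^\pm$. With $\alpha=\zeta/(\nu\cdot n)$, set
\begin{equation}\label{vF}
v^\pm=(\p X)^{-1}\big(W^\pm-(E\alpha)\nu\big),\qquad F^\pm=(\p X)^{-T}\,\PP_*\sum_j(W_j^\pm-w_j^\pm)\,\p W_j^\mp .
\end{equation}
The fields $v^\pm$ are tangent to $\p\Omega_*$, and
\begin{equation}\label{Fgrad}
F^\pm-\sum_j(W^\pm_j-w^\pm_j)\nab W_j^\mp\quad\text{is a gradient in }\Omega.
\end{equation}
We extend $v^\pm$ and $F^\pm$ from $\Omega_*$ to $\MM$ by a fixed linear operator which is bounded on every $H^b$, $b\ge0$.

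Lemma \ref{inv} and \eqref{KQ} give $\|W^\pm\|_s+\|v^\pm\|_s\lesssim\|U\|_{Y^s}$. The curl of $f\,\p g$ is $\p f\wedge\p g$. Hence \eqref{hodge} and Lemma \ref{prod}(2) give
\[
\|\PP_*(f\,\p g)\|_s\lesssim\|f\|_s\|g\|_r+\|f\|_r\|g\|_s,
\]
and this proves the bound for $F^\pm$.

\subsection{Control of $P$ and $R$}
Define $P$ by \eqref{pres}, and write $P=\cH k+P'$. Then
\[
-\Delta P'=\tr(\nab W^+\nab W^-)+\cH k,\qquad P'|_\Gamma=-\rho,\qquad\nab_nP'|_\Sigma=\II(W^+,W^-).
\]
By Lemma \ref{ell}(1),
\begin{equation}\label{Pest}
\|\cH k\|_{s-1/2}+\|P'\|_{s+1}\le\cC_r(1+\|U\|_{Y^s}).
\end{equation}
We define
\begin{equation}\label{R}
R=\cN k+\Delta_\Gamma\nab_nP'-(\nab_n\rho-|\II|^2)\nab_nP-\nab_\Gamma\kappa\cdot\nab_\Gamma k+\cQ(W^-,W^+).
\end{equation}
For smooth $U$, formula \eqref{K} shows that
\begin{equation}\label{Rid}
R=\cA k-\cK\nab P+\cQ(W^-,W^+).
\end{equation}
By \eqref{Pest}, $\cN k$ and $\nab_nP$ are controlled in $H^{s-2}$, and $\nab_nP'$ in $H^{s-1/2}$. The function $\nab_n\rho-|\II|^2\in H^{r-1}$ is a multiplier of $H^{s-2}$. This takes care of the first three terms in \eqref{R}, and \eqref{KQ} takes care of the last. For the fourth, apply Lemma \ref{prod}(2) with $p=q=r-2$ and $b=r-\frac52$. The condition $b<p+q-\frac{d-1}2$ is exactly $r>\frac d2+1$, and we get
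\[
|\nab_\Gamma\kappa\cdot\nab_\Gamma k|_{s-5/2}\lesssim1+|h|_{s+1}.
\]
This proves \eqref{tamebd}.

Each of the maps above is composed of bounded multilinear maps, smooth functions of $(h,\p h)$ or $\p X$, and inverses of isomorphisms which depend smoothly on $h$. They are therefore locally Lipschitz, and Proposition \ref{tame} is proved.
\hfill$\square$

\section{Boundary Estimates}\label{sec:bdry}
In this section we control the variation of the norms $|\cdot|_{b,h}$ under transport.

\begin{prop}\label{trans}
Let $h(t)\in\cB$ and $f(t)$ be $C^1$ in time with values in $C^\infty(\Gamma_*)$. Let $V$ be a field which moves $\Omega$ and is continuous in time with values in $C^\infty(\overline\Omega_*)$. For $-\frac12<b<r-\frac12$,
\begin{equation}\label{trans1}
\Big|\frac d{dt}|f|_{b,h}^2-2(D_Vf,f)_{b,h}\Big|\lesssim\|V\|_r|f|_b^2 .
\end{equation}
In particular, for fixed smooth $h,f$ and any smooth $v$ tangent to $\p\Omega_*$,
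\begin{equation}\label{trans2}
|(v\cdot\p f,f)_{b,h}|\lesssim\|v\|_r|f|_b^2 .
\end{equation}
\end{prop}

By \eqref{rs}, the range of $b$ contains both $s-1$ and $s-\frac52$. Estimate \eqref{trans2} is the time-independent case of \eqref{trans1}, with $V=(\p X)v$. Below we write $D=D_V$.

\subsection{The commutator with $\cA$}
Let $S=(\dive V)I-\nab V-(\nab V)^T$ and $\mu=\dive_\Gamma V$. Differentiate the interior expression for $(f,g)$ along the flow of $V$. Green's formula gives
\begin{equation}\label{base}
\frac d{dt}(f,g)=(Df,g)+(f,Dg)+\mathfrak e(f,g),\qquad\mathfrak e(f,g)=\int_\Omega S\nab\cH f\cdot\nab\cH g+(\dive V)\cH f\,\cH g.
\end{equation}
In particular $|\mathfrak e(f,f)|\lesssim\|V\|_r(f,f)$. Comparing \eqref{base} with the derivative of $\int_\Gamma g\,\cN f$, we find
\[
\int_\Gamma g\,\big([D,\cN]f+\mu\cN f\big)=\mathfrak e(f,g).
\]
Let $\phi$ solve $\dive(\nab\phi+S\nab\cH f)-\phi=(\dive V)\cH f$, with $\phi=0$ on $\Gamma$ and $(\nab\phi+S\nab\cH f)\cdot n=0$ on $\Sigma$. Test this equation with $\cH g$, which is $H^1(\Omega)$-orthogonal to $\phi$. The result is
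\[
[D,\cN]f=(\nab\phi+S\nab\cH f)\cdot n-\mu\cN f.
\]
Now $\|S\|_{r-1}+|\mu|_{r-3/2}\lesssim\|V\|_r$. Lemmas \ref{prod}(1) and \ref{ell}(1) and the trace theorem give
\begin{equation}\label{DN}
|[D,\cN]f|_{p-1}\lesssim\|V\|_r|f|_p,\qquad1<p\le r-\tfrac12 .
\end{equation}
Differentiating $\int_\Gamma\nab_\Gamma f\cdot\nab_\Gamma g$ in the same way, we obtain
\[
[D,\Delta_\Gamma]f=\dive_\Gamma(S_\Gamma\nab_\Gamma f)-\mu\Delta_\Gamma f,
\]
where $S_\Gamma$ is the tangential part of $\mu I-\nab V-(\nab V)^T$, so that $|S_\Gamma|_{r-3/2}\lesssim\|V\|_r$. Therefore $[D,\cA]=C_1+C_2$, with
\[
C_1f=(1-\Delta_\Gamma)[D,\cN]f-\dive_\Gamma(S_\Gamma\nab_\Gamma\cN f),\qquad C_2f=\mu\,\Delta_\Gamma\cN f.
\]
Both $S_\Gamma$ and $\mu$ are multipliers of $H^{-1/2}$ and of $H^{r-5/2}$. Together with \eqref{DN}, this shows that
\begin{equation}\label{Ci}
|C_if|_{p-3}\lesssim\|V\|_r|f|_p\qquad\text{for}\quad
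\begin{cases}
p\in\{\frac32,\,r-\frac12\}&\text{if }i=1,\\
p\in\{\frac52,\,r+\frac12\}&\text{if }i=2.
\end{cases}
\end{equation}

For dyadic $N$, let $\Pi_N$ be the spectral projection of $\Lambda$ onto $[N,2N)$. All the indices in \eqref{Ci} are covered by Lemma \ref{equiv}, so \eqref{Ci} implies
\[
\|\Pi_NC_i\Pi_{N'}\|_{\cX\to\cX}\lesssim\|V\|_r\,N^3(N'/N)^{p-1/2}.
\]
We use the larger value of $p$ when $N\ge N'$, and the smaller one otherwise. This yields
\begin{equation}\label{block}
\|\Pi_N[D,\cA]\Pi_{N'}\|_{\cX\to\cX}\lesssim\|V\|_r\max\{N,N'\}^3\times
\begin{cases}
(N'/N)^{r-1}&\text{if }N\ge N',\\
N/N'&\text{if }N\le N'.
\end{cases}
\end{equation}

\subsection{The commutator with fractional powers}
Let $\theta=b-\frac12\in(-1,r-1)$. At a fixed time, let $(e_i)$ be an orthonormal basis of $\cX$ with $\cA e_i=\lambda_ie_i$. The $e_i$ are smooth because $h$ is. For any real power $\varphi(\lambda)=\lambda^\beta$ we have the Daleckii--Krein formula (see \cite{BS})
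\begin{equation}\label{DK}
([D,\varphi(\cA)]e_j,e_i)=\frac{\varphi(\lambda_i)-\varphi(\lambda_j)}{\lambda_i-\lambda_j}\,([D,\cA]e_j,e_i),
\end{equation}
where the quotient means $\varphi'(\lambda_i)$ if $\lambda_i=\lambda_j$. We recall the proof. For $\varphi(\lambda)=(\tau+\lambda)^{-1}$, it is the identity
\[
[D,(\tau+\cA)^{-1}]=-(\tau+\cA)^{-1}[D,\cA](\tau+\cA)^{-1}.
\]
Since $h$ is smooth, the resolvent and this commutator are $O((1+\tau)^{-1})$ on each $H^p$, $p\ge0$. We may therefore differentiate $\cA^{-\beta}=\frac{\sin\pi\beta}\pi\int_0^\infty\tau^{-\beta}(\tau+\cA)^{-1}d\tau$, $0<\beta<1$, under the integral sign. The Leibniz rule then gives all other powers.

By \eqref{DK}, the matrix of $[D,\Lambda^\theta]\Lambda^{-\theta}$ is that of $[D,\cA]$ multiplied entrywise by $\mathfrak m(\lambda_i^{1/3},\lambda_j^{1/3})$, where
\[
\mathfrak m(x,x')=\frac{(x/x')^\theta-1}{x^3-x'^3}.
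\]
This function is smooth on $(0,\infty)^2$. On $[\frac12,4]^2$, the function $\mathfrak m(N\,\cdot,N'\,\cdot)$ and each of its derivatives are bounded by a constant times
\begin{equation}\label{mult}
\max\{1,(N/N')^\theta\}\,\max\{N,N'\}^{-3}.
\end{equation}
Multiply it by a cutoff equal to $1$ on $[1,2]^2$, and expand the product in a Fourier series. The coefficients are summable, with sum bounded by a constant times \eqref{mult}. Each Fourier mode acts on a matrix by multiplying it on the left and on the right by diagonal unitary operators. Hence \eqref{block} gives
\[
\|\Pi_N[D,\Lambda^\theta]\Lambda^{-\theta}\Pi_{N'}\|_{\cX\to\cX}\lesssim\|V\|_r\times
\begin{cases}
(N'/N)^{r-1-\max\{\theta,0\}}&\text{if }N\ge N',\\
(N/N')^{1+\min\{\theta,0\}}&\text{if }N\le N'.
\end{cases}
\]
Both exponents are positive. By Schur's test, $\|[D,\Lambda^\theta]f\|_\cX\lesssim\|V\|_r|f|_{b,h}$. Finally, \eqref{base} applied to $\Lambda^\theta f$ reads
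\[
\frac d{dt}|f|_{b,h}^2-2(Df,f)_{b,h}=2([D,\Lambda^\theta]f,\Lambda^\theta f)+\mathfrak e(\Lambda^\theta f,\Lambda^\theta f),
\]
and \eqref{trans1} follows.
\hfill$\square$

\section{Difference Estimates}\label{sec:diff}
In this section we compare two solutions at the level of the physical energy. We write $\delta f=f_1-f_2$ for the difference of quantities pulled back to $\Omega_*$.

\begin{prop}\label{diff}
Let $\uu_1,\uu_2$ be solutions on $[0,T]$ with $h_i(t)\in\cB$ and $\|\uu_i(t)\|_{\HH^r}\le K$. Then
\[
\cD:=|\delta h|_1+\|\delta W^+\|_0+\|\delta W^-\|_0
\]
satisfies $\cD(t)\le C(K,T)\,\cD(0)$.
\end{prop}

In the proof, constants depend on $K$, and $\Omega,\Gamma,n,\nab,D^\pm$ refer to the first solution. By the equations and Lemma \ref{ell}(1), $P_i$ is bounded in $H^{r-1/2}$, $\p_tW_i^\pm$ in $H^{r-3/2}$, and $\p_th_i$ in $H^{r-1/2}(\Gamma_*)\subset C^1$. This regularity justifies the computations below.

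\subsection{The boundary conditions}
We have $\|\p\,\delta X\|_{1/2}\lesssim\cD$. Subtracting the two divergence conditions gives $\|\dive\delta W^\pm\|_{1/2}\lesssim\cD$. The normal trace theorem for $L^2$ fields with $L^2$ divergence then gives
\begin{equation}\label{ntr}
|\delta W^\pm\cdot n|_{-1/2}\lesssim\cD.
\end{equation}
For either solution, the kinematic condition reads $\p_th=W^\pm\cdot\tilde n$, where $\tilde n=n/(\nu\cdot n)=\nab z-\p_ih\,\nab y^i$. Subtracting,
\begin{equation}\label{kin}
\delta W^\pm\cdot\tilde n_1=\p_t\delta h+\beta^\pm\cdot\p\,\delta h+\gamma^\pm\delta h,
\end{equation}
with $\beta^\pm$ and $\gamma^\pm$ bounded in $C^1(\Gamma_*)$. Hence $|\p_t\delta h|_{-1/2}\lesssim\cD$ and $\|\p_t\delta X\|_0\lesssim\cD$. The fields $v_i^\pm=(\p X_i)^{-1}(W_i^\pm-\p_tX_i)$ therefore satisfy $\|\delta v^\pm\|_0\lesssim\cD$.

Write $dx=\mathsf j(y,z)\,dS_*dz$ in the collar. On $\Gamma_h$ we have $(\nu\cdot n)\,dS=\mathsf j\,dS_*$, so the area is $\int_{\Gamma_*}\Phi(y,h,\p h)\,dS_*$ with
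\[
\Phi(y,z,p)=\mathsf j\,|\nab z-p_i\nab y^i|.
\]
The Hessian $\Phi_{pp}$ is positive definite, because $\nab z$ and the $\nab y^i$ are linearly independent. The first variation of the area gives $\mathsf j\kappa=\Phi_z-\dive_{\Gamma_*}\Phi_p$. Let a bar denote the average along the segment from $h_2$ to $h_1$. When we subtract these identities, the two terms $\overline{\Phi_{pz}}\cdot\p\,\delta h$ cancel, and we obtain
\begin{equation}\label{dkappa}
\mathsf j_1\,\delta\kappa=-\dive_{\Gamma_*}(G\,\p\,\delta h)+q\,\delta h,\qquad G=\overline{\Phi_{pp}},\quad q=\overline{\Phi_{zz}}-\dive_{\Gamma_*}\overline{\Phi_{pz}}-\kappa_2\overline{\mathsf j_z}.
\end{equation}
Here $G$ is uniformly positive and Lipschitz in $(t,y)$, and $q$ is bounded in $H^{r-1}$. Thus $|\delta\kappa|_{-1}+|q\,\delta h|_{1/2}\lesssim\cD$. Combining \eqref{ntr}--\eqref{dkappa} and integrating by parts,
\begin{equation}\label{bterm}
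\begin{aligned}
\int_\Gamma\delta\kappa\;\delta W^\pm\cdot n&=\int_{\Gamma_*}G\,\p\,\delta h\cdot\p\big(\p_t\delta h+\beta^\pm\cdot\p\,\delta h+\gamma^\pm\delta h\big)+O(\cD^2)\\
&=\frac12\frac d{dt}\int_{\Gamma_*}G\,\p\,\delta h\cdot\p\,\delta h+O(\cD^2).
\end{aligned}
\end{equation}

\subsection{The interior terms}
Subtracting the equations \eqref{els} gives
\[
D^\mp\delta W^\pm+\nab\delta P=-\delta v^\mp\cdot\p W_2^\pm-\delta\big((\p X)^{-T}\big)\p P_2 .
\]
The right side is $O(\cD)$ in $L^2$, since $H^{1/2}\cdot H^{r-3/2}\subset L^2(\Omega_*)$ for $r>\frac d2+1$. Hence
\begin{equation}\label{dW}
\frac12\frac d{dt}\int_\Omega|\delta W^\pm|^2=-\int_\Omega\nab\delta P\cdot\delta W^\pm+O(\cD^2).
\end{equation}
Fix a sign, and let $\phi$ solve $\Delta\phi=\dive\delta W^\pm$, with $\phi=0$ on $\Gamma$ and $\nab_n\phi=0$ on $\Sigma$. Then $\|\phi\|_{5/2}+|\nab_n\phi|_1\lesssim\cD$, and
\begin{equation}\label{dP}
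\int_\Omega\nab\delta P\cdot\delta W^\pm=\int_\Gamma\delta\kappa\;\delta W^\pm\cdot n-\int_\Gamma\delta\kappa\,\nab_n\phi+\int_\Omega\nab\delta P\cdot\nab\phi .
\end{equation}
The second term on the right is $O(\cD^2)$. To treat the third, note that for each solution the field $\nab P+W^-\cdot\nab W^+$ is divergence-free and tangent to $\Sigma$. It is thus orthogonal, in its own domain, to the gradient of the function with the same pull-back as $\phi$. Subtract these two identities and use the same product estimate. We get
\[
\begin{aligned}
\int_\Omega\nab\delta P\cdot\nab\phi&=-\int_\Omega(W_1^-\cdot\nab\delta W^+)\cdot\nab\phi+O(\cD^2)\\
&=\int_\Omega\delta W^+\cdot(W_1^-\cdot\nab)\nab\phi-\int_\Gamma(W_1^-\cdot n)(\delta W^+\cdot n)\nab_n\phi+O(\cD^2),
\end{aligned}
\]
which is $O(\cD^2)$ by \eqref{ntr}. Also $\frac d{dt}|\delta h|_0^2\le2|\p_t\delta h|_{-1/2}|\delta h|_{1/2}\lesssim\cD^2$. Together with \eqref{bterm}--\eqref{dP}, this gives, for both signs,
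\[
\frac d{dt}\Big(\int_\Omega|\delta W^\pm|^2+\int_{\Gamma_*}G\,\p\,\delta h\cdot\p\,\delta h+|\delta h|_0^2\Big)\lesssim\cD^2 .
\]
Adding the two inequalities and applying Gronwall's lemma proves Proposition \ref{diff}.
\hfill$\square$

\section{Closing the estimates}\label{sec:close}
We first treat smooth data. Theorem \ref{main} is then deduced in Section \ref{sec:rough}.

\begin{prop}\label{smooth}
Let $\uu_0$ be a smooth state with $|h_0|_{s_0+1}\le M$, $\|h_0\|_{L^\infty}\le\ell_0$ and $\|u_0\|_{s_0}+\|B_0\|_{s_0}\le M'$. There are $T=T(s_0,M,M',\ell_0)>0$ and a smooth solution on $[0,T]$ with data $\uu_0$ and $h(t)\in\cB$. Whenever $s_0\le r\le s\le r+\frac14$, it satisfies
\begin{equation}\label{tamesol}
\sup_{[0,T]}\|\uu\|_{\HH^s}\le C(\|\uu_0\|_{\HH^r})\,(1+\|\uu_0\|_{\HH^s}).
\end{equation}
\end{prop}

\subsection{The regularized system}
Let $U(0)=(h_0,\cK W_0^+,w_0^+,w_0^-)$, where $w_0^\pm$ are the extensions to $\MM$ of the pull-backs of $W_0^\pm=u_0\pm B_0$. Then $\|U(0)\|_{Y^s}\lesssim\|\uu_0\|_{\HH^s}$. By the characterization following \eqref{Wprop}, formula \eqref{W} returns $W_0^\pm$.

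For $\epsilon>0$, let $J=(1+\epsilon\cA)^{-1}$, and let $I$ be the Fourier multiplier $(1-\epsilon\sum_i\p_i^2)^{-1}$ on $\MM$. The operator $J$ depends on $h$. It commutes with $\cA$ and is a self-adjoint contraction for every inner product $(\cdot,\cdot)_{b,h}$. We solve
\begin{equation}\label{reg}
\begin{cases}
\cL\,\p_th=J\xi-J(v^+\cdot\p Jk);\\
\p_t\xi=-J\cA k-J(v^-\cdot\p J\xi)+R;\\
\p_tw^\pm=-I(v^\mp\cdot\p Iw^\pm)+F^\pm .
\end{cases}
\end{equation}
The left side of the first equation is $\p_tk$.

We have $J\cA=\epsilon^{-1}(1-J)$, and by Lemma \ref{equiv} the map $J:H^{s-5/2}\to H^{s-1}$ has norm $\lesssim\epsilon^{-1/2}$. By Proposition \ref{tame} and \eqref{Ltop}, system \eqref{reg} is an ordinary differential equation in $Y^s\cap\{h\in\cO\}$. Its vector field is locally Lipschitz and has norm at most $C_\epsilon\cC_r(1+\|U\|_{Y^s})$. Let $[0,T_\epsilon)$ be the maximal interval of existence in $Y^{s_0}$. Gronwall's lemma, applied in steps of $\frac14$ derivative, shows that $U\in C^1([0,T_\epsilon);Y^s)$ for every $s$. In particular Proposition \ref{trans} applies.

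\subsection{Gronwall-type argument}
Define
\[
\cE_s=1+|k|_{s-1,h}^2+|\xi|_{s-5/2,h}^2+\|w^+\|_{H^s(\MM)}^2+\|w^-\|_{H^s(\MM)}^2 .
\]
By \eqref{hk} and Lemma \ref{equiv},
\begin{equation}\label{coer}
\cE_s\simeq1+\|U\|_{Y^s}^2 .
\end{equation}
We claim that, uniformly in $\epsilon$,
\begin{equation}\label{gron}
\frac d{dt}\cE_s\le\cC_r\,\cE_s .
\end{equation}
The first equation of \eqref{reg} and Lemma \ref{inv} give
\begin{equation}\label{ht}
\|\p_tX\|_r\lesssim|\p_th|_{r-1/2}\le\cC_r .
\end{equation}
By \eqref{trans1} with $V=\p_tX$, the derivative of the two boundary terms in $\cE_s$ is
\[
2(\p_tk,k)_{s-1,h}+2(\p_t\xi,\xi)_{s-5/2,h}+O(\cC_r\cE_s).
\]
Now insert \eqref{reg}. The coupling terms cancel by \eqref{cancel}:
\[
(J\xi,k)_{s-1,h}-(J\cA k,\xi)_{s-5/2,h}=0.
\]
The transport terms are $(v^+\cdot\p Jk,Jk)_{s-1,h}$ and $(v^-\cdot\p J\xi,J\xi)_{s-5/2,h}$, and they are $O(\cC_r\cE_s)$ by \eqref{trans2}. The terms containing $R$ and $F^\pm$ are bounded by Proposition \ref{tame}. For the interior transport terms, apply to $w=Iw^\pm$ the Kato--Ponce estimate
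\[
|(v\cdot\p w,w)_{H^s}|\le C\big(\|\p v\|_{L^\infty}\|w\|_{H^s}+\|v\|_{H^s}\|\p w\|_{L^\infty}\big)\|w\|_{H^s}.
\]
This proves \eqref{gron}.

For the pair $(r,s)=(r_0,s_0)$, the constants in \eqref{coer} are uniform on $\cO$. Hence \eqref{gron} has the form $\frac d{dt}\cE_{s_0}\le C(\cE_{s_0})$. It follows that $\cE_{s_0}(t)\le\cE_{s_0}(0)+1$ for $t<\min\{T,T_\epsilon\}$, with $T=T(s_0,M,M',\ell_0)$. By \eqref{ht}, $|h(t)-h_0|_{s_0-1/2}\le Ct$. Interpolating with the bound in $H^{s_0+1}$ and decreasing $T$, we get $|h(t)-h_0|_{r_0+1}\le\frac1{2a}$. Therefore $T_\epsilon>T$.

Finally, \eqref{coer}, \eqref{gron} and induction in steps of $\frac14$ derivative give, for $r\ge s_0$,
\begin{equation}\label{tameU}
\sup_{[0,T]}\|U\|_{Y^s}\le C(\|U(0)\|_{Y^r})\,(1+\|U(0)\|_{Y^s}).
\end{equation}

\subsection{Recovering the MHD system}\label{sec:rec}
By \eqref{tameU} and \eqref{reg}, the regularized solutions are bounded in $C^1([0,T];Y^s)$ for every $s$, uniformly in $\epsilon$. A subsequence converges locally uniformly, together with all space derivatives. Since $|Jf-f|_{b,h}\le\epsilon|f|_{b+3,h}$, the limit solves
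\begin{equation}\label{lim}
\p_tk+v^+\cdot\p k=\xi,\qquad\p_t\xi+v^-\cdot\p\xi+\cA k=R,\qquad\p_tw^\pm+v^\mp\cdot\p w^\pm=F^\pm .
\end{equation}
It satisfies \eqref{tameU}, and by \eqref{lim} it is smooth in time as well. We now check that $(h,W^+,W^-)$ solves the original problem.

\paragraph*{The kinematic condition.}
On $\Gamma$, the field $W^+-\alpha\nu=(\p X)v^+$ is tangential. By \eqref{K} and \eqref{Wprop}, $\xi-\cL\alpha=v^+\cdot\p k$. The first equation in \eqref{lim} thus says that $\cL\p_th=\cL\alpha$, so $\p_th=\alpha$. Hence both $W^+$ and $W^-$ move $\Omega$, and $D^\pm=\p_t+v^\pm\cdot\p$.

\paragraph*{The momentum equations.}
Let $Z^\pm=D^\mp W^\pm+\nab P$, and write $W^\pm-w^\pm=\nab\phi^\pm$. The third equation in \eqref{lim} gives
\[
D^\mp W^\pm=F^\pm+\nab D^\mp\phi^\pm-\sum_j(W_j^\pm-w_j^\pm)\nab W_j^\mp ,
\]
so $Z^\pm$ is a gradient by \eqref{Fgrad}. Let $c(t)=\dive W^\pm$. By \eqref{pres}, $\dive Z^\pm=c'(t)$ in $\Omega$ and $Z^\pm\cdot n=0$ on $\Sigma$. Therefore $Z^\pm=\cG(Z^\pm\cdot n)$.

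By \eqref{Dk}, $D^-\xi=\cK(D^-W^+)+\cQ(W^-,W^+)$. On the other hand, \eqref{lim} and \eqref{Rid} give $D^-\xi=-\cK\nab P+\cQ(W^-,W^+)$. Hence $\cT(Z^+\cdot n)=\cK Z^+=0$, and $Z^+=0$ by Lemma \ref{inv}. In particular $c'=0$, so $c=c(0)=0$.

Finally, $D^+$ and $D^-$ are tangent to the space-time boundary, and so is their commutator $[D^+,D^-]=(Z^--Z^+)\cdot\nab$. Thus $Z^-\cdot n=0$, and $Z^-=0$.

We have obtained \eqref{els} and \eqref{BC}. Estimate \eqref{tamesol} follows from \eqref{tameU} and Proposition \ref{tame}, and Proposition \ref{smooth} is proved.
\hfill$\square$

\subsection{Rough data: proof of Theorem \ref{main}}\label{sec:rough}
Part (2) follows from Proposition \ref{diff}, since $r_0$, $M$ and $\ell_1$ can be chosen so that $\cB$ contains the surfaces of any two given solutions. For parts (1) and (3) we use the Bona--Smith argument \cite{BoS}, in the frequency envelope form of \cite{ABITZ}.

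Let $s\ge s_0$. For a triple on the reference domain, let $[\,\cdot\,]_b$ be its norm in $H^{b+1}\times H^b\times H^b$. We first make the constraints linear by the Piola transform
\[
\hat u=\det(\p X)(\p X)^{-1}u,\qquad\hat B=\det(\p X)(\p X)^{-1}B.
\]
The constraints now say that $\hat u$ and $\hat B$ are divergence-free on $\Omega_*$, that $\hat u$ is tangent to $\Sigma$, and that $\hat B$ is tangent to $\p\Omega_*$. The $L^2$-orthogonal projections onto these two spaces are bounded on $H^b(\Omega_*)$ for all $b\ge0$, by Lemma \ref{ell}(1) with $h=0$.

Decompose $(h_0,\hat u_0,\hat B_0)$ into dyadic pieces. For $h_0$ we use the spectral projections of $\Lambda_*$, and for the two fields we use the Fourier transform of their extensions to $\MM$. Let $d_i$ be the norm of the $i$-th piece in $H^{s+1}(\Gamma_*)\times H^s(\MM)^2$, and set
\[
c_j=2^{-j/4}+\sum_i2^{-|i-j|/4}d_i\qquad(j\ge0).
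\]
The sequence $(c_j)\in\ell^2$ depends continuously on $\uu_0\in\HH^s$. Sum the pieces with $i\le j$, apply the two projections, and invert the Piola transform associated with the truncated height. This produces smooth states $\uu_{0,j}$. For $j\ge j_0$ they satisfy the hypotheses of Proposition \ref{smooth} with $M'=C(M)$, and $j_0$ can be chosen uniformly near $\uu_0$. The matrices $(\p X)^{\pm1}$ of these states are bounded in $H^{s+1/2}$. Hence $[\uu_{0,j}]_s\le C$ and
\[
[\uu_{0,j}]_{s+1/4}\le C2^{j/4}c_j,\qquad[\uu_{0,j}-\uu_0]_0\le C2^{-js}c_j,
\]
where $C$ depends on $\|\uu_0\|_{\HH^s}$.

Let $\uu_j$ be the corresponding smooth solutions. They are defined on a common interval $[0,T]$ with $T=T(s_0,M,\ell_0)$. By \eqref{tamesol} and Proposition \ref{diff}, we have on this interval $[\uu_j]_s\le C$ and
\[
[\uu_{j+1}-\uu_j]_{s+1/4}\le C2^{j/4}c_j,\qquad[\uu_{j+1}-\uu_j]_0\le C2^{-js}c_j .
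\]
By Lemma \ref{sum}, $\uu_j$ converges in $C([0,T];\HH^s)$ to a limit $\uu$, and
\begin{equation}\label{tail}
\sup_{[0,T]}[\uu-\uu_j]_s\le C\Big(\sum_{i\ge j}c_i^2\Big)^{1/2}.
\end{equation}
The pressures converge in $H^{s-1/2}$ by Lemma \ref{ell}(1). So $\uu$ is a solution with data $\uu_0$, and it satisfies \eqref{apriori}. This proves (1).

For (3), let $\uu_0^{(m)}\to\uu_0$ in $\HH^s$. The envelopes converge in $\ell^2$, so the right side of \eqref{tail} tends to $0$ as $j\to\infty$, uniformly in $m$. For fixed $j$, the differences $\uu_j^{(m)}-\uu_j$ are bounded in $[\,\cdot\,]_{s+1/4}$. They tend to $0$ in $[\,\cdot\,]_0$, uniformly in time, by Proposition \ref{diff}. By interpolation they tend to $0$ in $[\,\cdot\,]_s$. Thus $\uu^{(m)}\to\uu$ in $C([0,T];\HH^s)$, and Theorem \ref{main} is proved.
\hfill$\square$

\section{Norm Inflation}\label{sec:infl}
In this section we prove Theorem \ref{sharp}. We may assume $\epsilon\le1$. Place the origin at a point of $\Omega_*$ outside the collar. Let $\BB_j$ be the closed ball of radius $j\varrho$ about the origin, where $\varrho\le1$ is so small that $\BB_5$ is embedded in $\Omega_*$ and does not meet the collar. Fix an integer $m>\frac d2+2$. We use Sections \ref{sec:pre}--\ref{sec:bdry} with $s_0=m$, $M=1$ and $h_0=0$.

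\subsection{Control of the boundary}
Our solutions will be large in $H^m$, so Theorem \ref{main} alone does not give a long enough lifespan. We first show that the free surface does not feel high frequencies located in the interior.

Suppose that $B$ and $\curl u$ are supported in $\BB_2$, so that $u$ is harmonic outside $\BB_2$. Let $\varphi$ be a radial mollifier supported in the interior of $\BB_1$. By the mean value property, we can define a divergence-free field $\tilde u$ by
\[
\tilde u=\varphi*u\ \text{ in }\BB_4,\qquad\tilde u=u\ \text{ outside }\BB_3 .
\]

\begin{lem}\label{shield}
For every $C_0$ there are $t_0,C_1>0$ with the following property. Consider a smooth solution on $[0,t_1]$, $t_1\le t_0$, with $h_0=0$ and $u_0=0$ on $\Gamma_*$. Suppose that on this interval $B$ and $\curl u$ are supported in $\BB_2$ and $\|W^\pm\|_{L^2}+\|\nab W^\pm\|_{L^2}\le C_0$. Then $h\in\cO$ and $|h|_{m+1}+\|\tilde u\|_m\le C_1$ on $[0,t_1]$.
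\end{lem}
\begin{proof}
We argue for as long as $h\in\cO$. Let $\xi=\cK u$ and
\[
e=1+|k|_{m-1,h}^2+|\xi|_{m-5/2,h}^2\simeq1+|h|_{m+1}^2+|\xi|_{m-5/2}^2 .
\]
The field $w=(\p X)^{-T}\PP_*((\p X)^T\tilde u)$ differs from $\tilde u$ by a gradient. We have $\curl\tilde u=\varphi*\curl u$, and $X$ is the identity on its support. So \eqref{hodge} gives $\|w\|_m\le C$. For $U=(h,\xi,w,w)$, with $w$ extended to $\MM$, both fields in \eqref{W} are equal to $\tilde u$. Let $\tilde P$ and $\tilde R$ be the pressure and the remainder associated with this $U$. By Proposition \ref{tame}, $\|\tilde u\|_m+|\tilde R|_{m-5/2}\le C(e)$.

The difference $P-\tilde P$ satisfies homogeneous boundary conditions. Its Laplacian $g$ is supported in $\BB_3$, and $\|g\|_{L^1}\le C(e)$. By Newton's theorem, $g-\varphi*g$ is the Laplacian of a function supported in $\BB_4$. Thus, outside $\BB_4$, $P-\tilde P$ coincides with the solution of the same problem with source $\varphi*g$. Lemma \ref{ell}(1) and \eqref{KQ} give $|\cK\nab(P-\tilde P)|_{m-5/2}\le C(e)$.

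Near $\Gamma$ we have $W^\pm=\tilde u$. By \eqref{Dk} and \eqref{Rid},
\[
D_{\tilde u}k=\xi,\qquad D_{\tilde u}\xi+\cA k=\tilde R-\cK\nab(P-\tilde P).
\]
Proposition \ref{trans} with $V=\tilde u$, together with \eqref{cancel}, gives $e'\le C(e)$. The value $e(0)$ depends only on the reference geometry, so $e\le e(0)+1$ for a uniform time. Finally $|\p_th|_{m-1/2}\le C(e)$, so by interpolation $|h|_{r_0+1}\le\frac1{2a}$ if $t_0$ is small. Hence $h$ does not leave $\cO$.
\end{proof}

\subsection{The initial data}
Let $1<s\le\frac d2+1$. Take $t_0$ from Lemma \ref{shield} with $C_0=2+2|\Omega_*|^{1/2}$. Let $t_*=\min\{t_0,\epsilon\}$, and define $L$ by $e^{sLt_*}=4\epsilon^{-2}$. Let $A=\mathrm{diag}(L,-L,0,\dots,0)$.

By cutting off the stream function $x_1x_2$, we find a smooth divergence-free field $Y$, supported in $\BB_1$, which equals $(x_1,-x_2,0,\dots,0)$ near $0$. Put
\[
\overline W(x)=\frac LK\sum_{j=1}^K2^{-j}Y(2^jx).
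\]
Then $\overline W=Ax$ in a neighborhood of $0$. Since $\|2^{-j}Y(2^j\cdot)\|_{H^b}\le C2^{j(b-1-d/2)}$ for $b\ge0$, Lemma \ref{sum} gives $\|\overline W\|_{H^{d/2+1}}\le CLK^{-1/2}$. We fix $K$ so that this is at most $\epsilon/2$.

Next choose $\chi_0\in C_c^\infty$ with $\|\chi_0\|_{L^2}=\epsilon/2$. We take its support so close to $0$ that $e^{tA}\operatorname{supp}\chi_0$ stays in the neighborhood above for $0\le t\le t_*$. For $N$ large, let
\[
\psi_0=N^{-s-1}\chi_0\sin(Nx_2),\qquad\psi(t,x)=e^{-Lt}\psi_0(e^{-tA}x),\qquad Z=(\p_{x_2}\psi,-\p_{x_1}\psi,0,\dots,0).
\]
From now on, $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with everything else fixed, uniformly for $t\le t_*$. The field $Z$ is divergence-free, and its first component is transported exactly by $\overline W$. In Eulerian variables,
\begin{equation}\label{Z1}
(\p_t+\overline W\cdot\nab)Z=O(N^{-s-1}),\qquad\nab Z=O(N^{1-s})\qquad\text{in }L^\infty .
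\end{equation}
The leading term of $Z$ is $N^{-s}\chi_0(e^{-tA}x)\cos(Ne^{Lt}x_2)$, in the first component. So for every real $b$,
\begin{equation}\label{Z2}
\|Z(t)\|_{H^b(\MM)}=(1+o(1))\,\frac\epsilon{2\sqrt2}\,N^{-s}(Ne^{Lt})^b .
\end{equation}
We take $h_0=0$, $W_0^+=\overline W$ and $W_0^-=Z(0)$. For large $N$, $\|u_0\|_{H^s}+\|B_0\|_{H^s}\le\epsilon$.

\subsection{The lifespan}
Let $T^*$ be the supremum of the times up to which a smooth solution exists and satisfies
\begin{equation}\label{boot}
\|W^+-\overline W\|_{C^1(\Omega(t))}+\|W^-\|_{C^1(\Omega(t))}<\varrho .
\end{equation}
Since $s>1$, Theorem \ref{main} gives $T^*>0$ for large $N$. We claim that $T^*>t_*$ for large $N$.

Let $t\le t_*$ and $t<T^*$. Outside $\BB_1$ we have $|u|<\varrho$, so the particles which start in $\BB_1$ stay in $\BB_2$. Along all other particles $B$ remains zero, by the second equation in \eqref{MHD}. The vorticity equation then shows that $\curl u$ also remains zero along them. By \eqref{boot} and the conservation of volume, Lemma \ref{shield} applies.

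The fields $W^\pm-\tilde u$ are divergence-free and supported in $\BB_3$. Let $\omega^\pm_{ij}=\nab_iW_j^\pm-\nab_jW_i^\pm$, and fix $0<\gamma<\min\{1,s-1\}$. The elliptic estimates in $\R^d$ and the bound for $\tilde u$ give
\[
\|W^\pm\|_{C^{1,\gamma}}\le C(1+\|\omega^\pm\|_{C^\gamma}),\qquad\|W^\pm\|_{H^m}\le C(1+\|\omega^\pm\|_{H^{m-1}}).
\]
The vorticities are supported in $\BB_2$ and solve
\[
D^\mp\omega_{ij}^\pm=\nab_jW^\mp\cdot\nab W_i^\pm-\nab_iW^\mp\cdot\nab W_j^\pm .
\]
By \eqref{boot}, $W^\pm$ is bounded in $C^1$ independently of $N$. The standard transport and product estimates therefore show that $1+\sum_\pm\|\omega^\pm\|_{C^\gamma}$ and $1+\sum_\pm\|\omega^\pm\|_{H^{m-1}}$ grow at most by a factor independent of $N$. Since $\|Z(0)\|_{C^{1,\gamma}}=O(N^{1+\gamma-s})$, we obtain
\begin{equation}\label{hol}
\|W^\pm\|_{C^{1,\gamma}}=O(1),\qquad\|\uu\|_{\HH^m}\le C(N).
\end{equation}

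Next, $|\Gamma(t)|\ge|\Gamma_*|$. This is clear for the slab, and for the ball it is the isoperimetric inequality. Apply \eqref{energy} first to $W^-$ with $Y=0$, and then to $W^+$ with $Y=\overline W$. We get
\begin{equation}\label{L2}
\|W^-\|_{L^2}+\|W^+-\overline W\|_{L^2}=O(N^{-s}).
\end{equation}
By interpolation between \eqref{hol} and \eqref{L2}, the left side of \eqref{boot} is $o(1)$. If $T^*\le t_*$, the bound in $\HH^m$ and Theorem \ref{main} would continue the smooth solution, and \eqref{boot} with it, beyond $T^*$. This proves the claim.

\subsection{Growth of the norm}
Since $Z$ is divergence-free and compactly supported in the fluid, it is orthogonal to $D^+W^-=-\nab P$. By \eqref{Z1} and \eqref{L2},
\[
\frac d{dt}\int_{\Omega(t)}W^-\cdot Z=\int_{\Omega(t)}W^-\cdot D^+Z=O(N^{-2s-1})+O(N^{1-3s})=o(N^{-2s}).
\]
Hence $\int W^-(t_*)\cdot Z(t_*)=(1+o(1))\|Z(0)\|_{L^2}^2$. By duality and \eqref{Z2},
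\[
\|W^-(t_*)\|_{H^s}\ge(1+o(1))\frac{\|Z(0)\|_{L^2}^2}{\|Z(t_*)\|_{H^{-s}(\MM)}}=(1+o(1))\frac{\epsilon\,e^{sLt_*}}{2\sqrt2}=\frac{\sqrt2+o(1)}\epsilon .
\]
This proves Theorem \ref{sharp} for $1<s\le\frac d2+1$.

It remains to treat the slab with $d\ge3$ and $0<s\le1$. Here the classical two-and-a-half dimensional flows (see \cite{DM}) suffice. Let $(\mathsf r,\vartheta)$ be polar coordinates in the $(x_1,x_d)$-plane. Choose $\Theta,g\in C_c^\infty(0,\varrho)$ with $g\not\equiv0$ and $\Theta'\ne0$ on $\operatorname{supp}g$. Then
\[
h=0,\qquad B=0,\qquad u=\Theta(\mathsf r)\,\p_\vartheta+g(\mathsf r)\cos\big(\vartheta-t\Theta(\mathsf r)\big)\,\p_{x_2},\qquad P=-\int_{\mathsf r}^\infty\tau\,\Theta(\tau)^2\,d\tau
\]
is a smooth global solution. As $t\to\infty$, the component $u_2(t)$ tends weakly to $0$, while its support and its $L^2$ norm stay fixed. By Rellich's theorem, $\|u(t)\|_{\dot H^s(\R^2)}\to\infty$. For $\lambda\ge1$, consider the rescaled solution $\beta\lambda^{1-s}u(\beta\lambda^{2-s}t,\lambda x_1,\lambda x_d)$, extended by zero. Its $H^s$ norm is comparable to $\beta\|u(\beta\lambda^{2-s}t)\|_{\dot H^s(\R^2)}$, uniformly in $\lambda$. Choosing $\beta$ small and then $\lambda$ large completes the proof.
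\hfill$\square$

\end{document}
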